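\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\dom}{\succeq_S}

\title{\textbf{On the Lehmann Order beyond One Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Lehmann's comparison of experiments to states that carry no order. The extension
ranks experiments by their value in all decision problems that are submodular in the
likelihoods, a class that includes decoding, search, and betting. We show that it is generated
by garbling and by one state-dependent operation, the sorting of two signals. When the better
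experiment is finite, positive, and has monotone likelihood ratios, the comparison reduces to
adjacent pairs of states, so it agrees with Lehmann's. For location experiments in $\R^d$, we
show that Gaussian noise is dominated by every noise that is more log-concave than it. Gaussian
noise is therefore the worst such noise for every input distribution and every codebook. We
also obtain the capacity regions of a class of non-degraded broadcast channels with log-concave
noise.
\end{abstract}

\section{Introduction}

Two instruments measure an unknown point $x\in\R^d$, one reporting $x+Z$ and the other $x+W$.
Deciding which is better is an old problem in the comparison of experiments. The criterion of
Blackwell (1953), dominance in all decision problems, rarely decides it. For noises with
densities, it holds only if $W$ is distributed as $Z$ plus an independent term (Boll, 1955; see
Torgersen, 1991). By Cram\'er's theorem, no non-Gaussian noise is then better than a Gaussian
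one. A Gaussian error conditioned to lie in a small ball is not ranked above the unconditioned
error.

Lehmann (1988) removed this difficulty on the line. He restricted attention to experiments with
the monotone likelihood ratio property (MLRP) and to monotone decision problems. He found that
one log-concave noise is then better than another exactly when it is an increasing contraction
of it. Both restrictions refer to an ordering of the states, so the theorem says nothing when
$d\ge2$. To our knowledge, it has remained open to find a comparison that needs no ordering,
agrees with Lehmann's under the MLRP, and ranks multivariate noises by contraction.

In this paper, we provide such a comparison. We call a decision problem a \emph{substitutes
problem} if evidence for one state never raises the payoff that the optimal action earns in
another. Guessing the state, searching for it, and betting on it are examples. One experiment
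dominates another in the \emph{substitutes order} if it is at least as valuable in all of these
problems.

To see what the order adds to Blackwell's, consider three states (rows) and two signals
(columns):
\[
P=\begin{bmatrix}0.9&0.1\\0.5&0.5\\0.1&0.9\end{bmatrix},\qquad
Q=\begin{bmatrix}0.9&0.1\\0.5&0.5\\0.9&0.1\end{bmatrix}.
\]
In every garbling of $P$ the middle row is the average of the other two, so $Q$ is not a
garbling of $P$. Instead, $Q$ exchanges the two signals in the state where the first is the less
likely one. We call this \emph{sorting} the two signals. Sorting helps a decision maker who only
asks whether the middle state has occurred. It never helps one who must locate the state.

Our first result shows that sorting is the only new operation. Up to arbitrarily small
perturbations, $P$ dominates $Q$ if and only if $Q$ can be reached from $P$ by garblings and
sortings (Theorem~\ref{thm:sort}).

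Our second result identifies the order when the better experiment is finite, positive, and
satisfies the MLRP. It then dominates $Q$ if and only if it is Blackwell more informative on
each pair of adjacent states (Theorem~\ref{thm:mlrp}). If $Q$ also satisfies the MLRP, this is
Lehmann's order. The theorem, however, places no condition on $Q$.

Our third result concerns location experiments in every dimension
(Theorem~\ref{thm:location}). Let $G$ be standard Gaussian in $\R^d$, and let $Z$ have density
$e^{-U}$ with $U(z)-|z|^2/2$ convex. Then $Z$ dominates $G$. In particular,
\begin{equation}\label{eq:intro}
I(X;X+Z)\ge I(X;X+G)
\end{equation}
for \emph{every} independent input $X$, and \emph{every} codebook has a weakly smaller optimal
decoding error under $Z$ than under $G$. Neither symmetry nor independence of the coordinates
of $Z$ is assumed. The same theorem shows that shrinking any log-concave noise improves it.

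\paragraph{Related Literature}
Lehmann's order has been developed by Jewitt (2007), Quah and Strulovici (2009), Di Tillio,
Ottaviani, and S{\o}rensen (2021), and Kim (2023), in each case with ordered states. Kim
represents it by state-dependent garblings. Cheng and Kim (2026) generate it by local
operations, and prove that mutual information and weighted $p$-norms of the likelihoods respect
it. Theorem~\ref{thm:sort} is a generation result of the same kind without ordered states.
Theorem~\ref{thm:mlrp} extends their two examples to all substitutes problems, and drops the
MLRP for the worse experiment.

Two recent orders also dispense with ordered states. The linear-Blackwell order of Chen (2025)
tests all problems with two actions, and requires monotone dominance under every ordering of the
states. The dividing-the-pie order of Whitmeyer and Zhao (2026) compares a target state with
deviations from it, and is designed for incentive problems. Both use classes of test problems
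different from ours.

The proof of Theorem~\ref{thm:sort} uses the duality between transfers and classes of
functions, familiar from the supermodular order (M\"uller, 2013; Meyer and Strulovici, 2015).
Theorem~\ref{thm:mlrp} is a rearrangement inequality in the tradition of Lorentz (1953). For the
problem of guessing the state, it can also be derived from the tree bound of Hunter (1976).

The classical statement that Gaussian noise is the worst requires a Gaussian input (Ihara, 1978;
Diggavi and Cover, 2001). Under a variance constraint it fails for binary inputs (Shamai and
Verd\'u, 1992). Under our curvature constraint, the case of two codewords follows from the
isoperimetric inequality of Bakry and Ledoux (1996), and the scalar case is within reach of
Lehmann's theory. We know of no earlier proof of \eqref{eq:intro} for general inputs and
multivariate noise. Ours rests on the contraction theorem of Caffarelli (2000). Aishwarya et al.\
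(2023) and Aishwarya and Li (2025) contract the input and hold the noise fixed. The former prove
$h(\lambda X+W)\le h(X+W)$, along with its R\'enyi versions, for $0<\lambda<1$ and log-concave
$X$ and $W$. Our scaling result gives the Shannon inequality with no convexity assumption on $X$.
For uniform noise, it also recovers the theorem of Rehder (1980) on unions of translates of a
convex set.

\section{Preliminaries}\label{sec:prelim}

The states are $1,\dots,n$, with $n\ge2$. An \emph{experiment} $P=(P_1,\dots,P_n)$ is a list of
probability measures on a standard Borel space of signals. Let $p=(p_1,\dots,p_n)$ be their
densities with respect to a $\sigma$-finite measure $\nu$. For a continuous, positively
homogeneous function $\Phi:\R^n_+\to\R$, set
\[
\Phi(P)=\int\Phi(p(s))\,\nu(ds).
\]
This number is finite and does not depend on $\nu$. An experiment with $m$ signals is an
$n\times m$ stochastic matrix, and $\Phi(P)$ is then the sum of $\Phi$ over its columns.

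\subsection{Information Orders}

Suppose that action $a$ pays $u_i(a)$ in state $i$, with the prior absorbed in the payoffs. The
value of $P$ is then $\Phi(P)$, where $\Phi(v)=\sup_a\sum_iu_i(a)v_i$ is sublinear. We say that
$P$ is \emph{Blackwell more informative} than $Q$ if $\Phi(P)\ge\Phi(Q)$ for all continuous
sublinear $\Phi$. Write $\vee$ and $\wedge$ for the coordinatewise maximum and minimum.

\begin{definition}
Let $\cS$ be the set of continuous sublinear functions $\Phi:\R^n_+\to\R$ that are submodular:
\[
\Phi(v\vee v')+\Phi(v\wedge v')\le\Phi(v)+\Phi(v')\qquad\text{for all }v,v'\in\R_+^n.
\]
We say that $P$ dominates $Q$ in the \textbf{substitutes order}, written $P\dom Q$, if
$\Phi(P)\ge\Phi(Q)$ for all $\Phi\in\cS$.
\end{definition}

When $\Phi$ is smooth, $\partial_i\Phi(v)$ is the payoff in state $i$ of the action that is
optimal at $v$. Submodularity says that this payoff weakly falls when $v_j$ rises, for $j\neq i$.
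The order is transitive, is implied by Blackwell's, and does not depend on how the states are
labeled.

\subsection{Substitutes Problems}

The next lemma lists the main examples.

\begin{lemma}\label{lem:examples}
For every prior $c$, the following functions belong to $\cS$:
\begin{enumerate}[(a)]
\item the sum of the $L$ largest among $c_1v_1,\dots,c_nv_n$, for $1\le L\le n$;
\item $\sum_ic_iv_i\log(v_i/\sum_jc_jv_j)$, with $0\log0=0$;
\item $(\sum_ic_iv_i^\alpha)^{1/\alpha}$ for $\alpha>1$, and its negative for $0<\alpha<1$;
\item every continuous sublinear function of two of the coordinates.
\end{enumerate}
\end{lemma}

In (a), $\Phi(P)$ is the largest probability that a list of $L$ guesses contains the state.
Nonnegative combinations over $L$ give the values of sequential search problems. In (b),
$\Phi(P)$ is the mutual information, which is also the value of $P$ to a bettor with logarithmic
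utility. Part (c) gives Sibson's mutual information of each order $\alpha$, and hence Gallager's
function. Part (d) covers all decision problems that involve only two states.

The order also passes from one use of a channel to many.

\begin{lemma}\label{lem:codes}
Suppose $P\dom Q$. Assign to each of finitely many messages a word in $\{1,\dots,n\}^k$, and
observe each letter independently through $P$ or through $Q$. As experiments about the message,
the first dominates the second in the substitutes order.
\end{lemma}

\section{Generating the Order by Sorting}\label{sec:sort}

In this section experiments are finite, and we disregard the order of the columns and any zero
columns. Consider three operations:
\begin{itemize}
\item \emph{splitting} replaces a column $v$ by $\lambda v$ and $(1-\lambda)v$, where
$\lambda\in[0,1]$;
\item \emph{merging} replaces two columns $v,v'$ by $v+v'$;
\item \emph{sorting} replaces two columns $v,v'$ by $v\vee v'$ and $v\wedge v'$.
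\end{itemize}
Each preserves the row sums, and the first two generate all garblings. Write $A\to B$ if
finitely many of these operations transform the nonnegative matrix $A$ into $B$.

For $\epsilon\in(0,1)$, let $P^\epsilon=[(1-\epsilon)P,\ \epsilon I]$ be the experiment that
reveals the state with probability $\epsilon$ and otherwise runs $P$. If $Q$ has $m$ signals,
let $Q_\epsilon=(1-\epsilon)Q+(\epsilon/m)J$, where $J$ is the $n\times m$ matrix of ones.

\begin{theorem}\label{thm:sort}
For finite experiments, $P\dom Q$ if and only if $P^\epsilon\to Q_\epsilon$ for every
$\epsilon\in(0,1)$.
\end{theorem}

Sufficiency holds because no operation raises the value of any $\Phi\in\cS$. For necessity, a
separation argument expresses the difference between the two experiments, slightly perturbed, as
a formal sum of operations. These operations may act on columns that $P$ does not have. We
obtain such columns in small quantity from the revealing part of $P^\epsilon$, and use them
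repeatedly.

\section{Experiments with Monotone Likelihood Ratios}\label{sec:mlrp}

A finite experiment $P$ with positive entries satisfies the \emph{MLRP} if
$P_{k+1,j}/P_{kj}$ is nondecreasing in $j$ for each $k<n$. Two MLRP experiments are ranked by
Lehmann's order if and only if their restrictions to each pair of adjacent states are ranked by
Blackwell's (Jewitt, 2007).

\begin{theorem}\label{thm:mlrp}
Let $P$ be a finite MLRP experiment with positive entries, and let $Q$ be any experiment. Then
$P\dom Q$ if and only if $(P_k,P_{k+1})$ is Blackwell more informative than $(Q_k,Q_{k+1})$ for
every $k<n$. In particular, the substitutes order and the Lehmann order coincide on finite
positive MLRP experiments.
\end{theorem}

The proof constructs, for each smooth $\Phi\in\cS$, two-state problems
$\varphi_1,\dots,\varphi_{n-1}$ with
\begin{equation}\label{eq:majorant}
\Phi(v)\le\sum_{k<n}\varphi_k(v_k,v_{k+1})
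\end{equation}
on the relevant range of $v$, and with equality at every column of $P$. They are determined by
first-order conditions along a curve through the columns of $P$. To prove the inequality away
from the curve, we start where the gap is largest and follow a path back to the curve along
which the gap cannot fall.

\section{Location Experiments}\label{sec:location}

For random vectors $Z$ and $W$ in $\R^d$, write $Z\dom W$ if, for every finite list
$x_1,\dots,x_n\in\R^d$, the experiment that reports $x_i+Z$ in state $i$ dominates the one that
reports $x_i+W$.

\subsection{A Criterion in Terms of Odds}

Suppose that an observer of $P$ can form a belief, not necessarily the Bayesian one, whose odds
in favor of the true state are at least those implied by $Q$. The next lemma shows that this is
enough. The coupling in it may depend on the state, but the belief rule may not.

\begin{lemma}\label{lem:odds}
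Let $Q$ have densities $q$, and let $w$ be a measurable map from the signals of $P$ to $\R^n_+$.
Suppose that for each state $i$ there is a coupling $(S,Y)$ of $P_i$ and $Q_i$ under which,
almost surely,
\[
w_i(S)>0\qquad\text{and}\qquad
\frac{w_j(S)}{w_i(S)}\le\frac{q_j(Y)}{q_i(Y)}\quad\text{for all }j.
\]
Then $P\dom Q$.
\end{lemma}

\subsection{Contractions of the Noise}

A density is \emph{log-concave} if it equals $e^{-U}$ with $U:\R^d\to(-\infty,\infty]$ convex.
It is \emph{strongly log-concave} if, moreover, $U(z)-|z|^2/2$ is convex. For example, a
standard Gaussian conditioned on a convex set with nonempty interior is strongly log-concave.

\begin{theorem}\label{thm:location}
Let $G$ be standard Gaussian in $\R^d$, and let $W$ have a log-concave density.
\begin{enumerate}[(a)]
\item If $\phi:\R^d\to\R$ is convex and differentiable and $\nabla\phi$ is $1$-Lipschitz, then
$\nabla\phi(G)\dom G$. In particular, $Z\dom G$ for every $Z$ with a strongly log-concave
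density.
\item $\lambda W\dom W$ for every $\lambda\in(0,1)$.
\item If $d=1$ and $T$ is nondecreasing and $1$-Lipschitz, then $T(W)\dom W$.
\end{enumerate}
\end{theorem}

Part (c) recovers Lehmann's criterion for the substitutes order. Part (a) is its multivariate
form, with gradients of convex functions in the role of increasing maps. The belief rule comes
from the Legendre transform $\phi^*$: after the signal $s$, the observer gives the point $x$ the
weight $e^{-\phi^*(s-x)}$.

\begin{remark}
The curvature bound in (a) cannot be lowered, because $\sigma G$ is strictly worse than $G$ for
$\sigma>1$. Nor can it be replaced by a variance bound. For the equiprobable codewords $\pm1$, a
noise uniform on $\{-1,1\}$ gives error probability $1/4$, while standard Gaussian noise gives
less than $0.16$.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Worst-Case Additive Noise}

Inputs are taken to be independent of the noise.

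\begin{corollary}\label{cor:noise}
Suppose $Z\dom W$, as for any pair in Theorem~\ref{thm:location}.
\begin{enumerate}[(a)]
\item For every finite codebook of any block length, every prior, and every list size, the
optimal decoding error under independent copies of $Z$ is at most that under independent copies
of $W$.
\item $I(X;X+Z)\ge I(X;X+W)$ for every random vector $X$ in $\R^d$.
\end{enumerate}
\end{corollary}

Thus, for strongly log-concave $Z$ and whenever the differential entropies are finite,
\[
h(X+Z)-h(Z)\ge h(X+G)-h(G).
\]
Likewise, for log-concave noise in any dimension, $t\mapsto I(X;tX+W)$ is nondecreasing on
$(0,\infty)$. In general, neither fact follows from the data processing inequality, since the
worse channel need not be a garbling of the better one.

\subsection{Broadcast Channels}

Receiver 1 of a broadcast channel is \emph{more capable} than receiver 2 if
$I(X;Y_1)\ge I(X;Y_2)$ for every input distribution. El Gamal (1979) showed that the capacity
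region for private messages is then the set of pairs $(R_1,R_2)\ge0$ satisfying
\begin{equation}\label{eq:bc}
R_2\le I(A;Y_2),\qquad
R_1+R_2\le\min\{I(X;Y_1\mid A)+I(A;Y_2),\ I(X;Y_1)\}
\end{equation}
for some Markov chain $A\to X\to(Y_1,Y_2)$. With a finite input alphabet, his converse applies
unchanged to continuous outputs, and achievability follows by quantizing them.
Corollary~\ref{cor:noise}(b) verifies his hypothesis.

\begin{corollary}
Let the input range over a finite subset of $\R^d$, and let $Y_1=X+Z$ and $Y_2=X+W$ be memoryless
channels. Suppose that $Z$ is strongly log-concave and $W$ is standard Gaussian, or that $W$ is
log-concave and $Z$ is distributed as $\lambda W$ with $0<\lambda<1$. Then \eqref{eq:bc} is the
capacity region.
\end{corollary}

\subsection{Private Counts}

A mechanism $Q$ for a count in $\{0,\dots,N\}$, $N\ge1$, is $\epsilon$-differentially private if
$e^{-\epsilon}Q_k\le Q_{k+1}\le e^\epsilon Q_k$ for all $k<N$. The \emph{truncated geometric
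mechanism} adds integer noise with probabilities proportional to $e^{-\epsilon|z|}$ and clips the
result to $[0,N]$. It is known to be optimal for losses that increase with the distance from the
true count (Ghosh, Roughgarden, and Sundararajan, 2012) and for monotone decision problems
(Schmutte and Yoder, 2022). Theorem~\ref{thm:mlrp} adds all substitutes problems.

\begin{corollary}\label{cor:dp}
For $\epsilon>0$, the truncated geometric mechanism dominates every $\epsilon$-differentially
private mechanism for the count in the substitutes order. In particular, it maximizes mutual
information for every prior.
\end{corollary}

\section{Conclusion}

The substitutes order carries Lehmann's comparison to unordered states. It has a description by
elementary operations, agrees with his order on finite positive MLRP experiments, and ranks
multivariate noises by contraction.

Two limits should be noted. First, squared-error estimation is not a substitutes problem when
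there are three or more states, so our multivariate results make no claim about it. Second, for
$d\ge2$, Theorem~\ref{thm:location} gives sufficient conditions only. We do not characterize all
noises that dominate the Gaussian. In particular, we do not know whether $T(G)\dom G$ for every
$1$-Lipschitz map $T$.

\appendix
\part*{Appendix}

\section{Proofs for Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:examples}]
All the functions are continuous and sublinear, so we check submodularity.

(a) The function equals $\min_{t\in\R}\{Lt+\sum_i(c_iv_i-t)^+\}$. The expression in braces is
submodular in $(v,t)$, since each $(c_iv_i-t)^+$ is a convex function of a difference. Take
minimizers $t,t'$ for $v,v'$, and use $t\vee t'$ for $v\vee v'$ and $t\wedge t'$ for
$v\wedge v'$.

(b) and (c) On the open orthant, the mixed partial derivatives are $-c_ic_j/\sum_kc_kv_k$ and
$-|\alpha-1|\,c_ic_j(v_iv_j)^{\alpha-1}(\sum_kc_kv_k^\alpha)^{1/\alpha-2}$, respectively. Both
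are nonpositive, and submodularity extends to the boundary by continuity.

(d) Let $v,v'\in\R^2_+$ be incomparable, the other case being trivial. They are linearly
independent, and $v\vee v'$ and $v\wedge v'$ lie in the cone that they span and sum to $v+v'$.
Hence $v\vee v'=av+bv'$ and $v\wedge v'=(1-a)v+(1-b)v'$ for some $a,b\in[0,1]$. Sublinearity
gives the inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:codes}]
Replace $P$ by $Q$ one position at a time. Let $f(a)$ be the letter of message $a$ in the current
position. Fix the signals in all other positions, and let $r_a$ be their joint density under
message $a$. If $\Phi$ is continuous, sublinear, and submodular on the space indexed by messages,
then $v\mapsto\Phi((r_av_{f(a)})_a)$ belongs to $\cS$, because the inner map is linear and
preserves $\vee$ and $\wedge$. Apply $P\dom Q$ to this function and integrate over the other
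signals.
\end{proof}

The proofs of Theorem~\ref{thm:mlrp} and Lemma~\ref{lem:odds} use a reduction to smooth test
functions. Call $\Phi\in\cS$ \emph{smooth} if, for every set $K$ of coordinates and all fixed
values of the others, it is $C^\infty$ on $(0,\infty)^K$.

\begin{lemma}\label{lem:smooth}
If $\Phi(P)\ge\Phi(Q)$ for all smooth $\Phi\in\cS$, then $P\dom Q$. Every smooth $\Phi\in\cS$ has
the following properties.
\begin{enumerate}[(i)]
\item If $v_i,w_i>0$ and $w/w_i\le v/v_i$, then $\partial_i\Phi(w)\ge\partial_i\Phi(v)$.
\item If the support of $v$ is contained in that of $w$, then
$\sum_{i:v_i>0}v_i\,\partial_i\Phi(w)\le\Phi(v)$, with equality for $v=w$. In particular,
$\partial_i\Phi(w)\le\Phi(e_i)$ whenever $w_i>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Phi\in\cS$, put $\Phi_\epsilon(v)=\E\,\Phi(\xi_1v_1,\dots,\xi_nv_n)$, where the $\xi_i$ are
independent with a $C^\infty$ density supported in $[1-\epsilon,1+\epsilon]$. Then
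$\Phi_\epsilon\in\cS$, and the change of variables $y_i=\xi_iv_i$ for $i\in K$ shows that it is
smooth. As $\epsilon\to0$, it converges to $\Phi$ uniformly on the simplex. Its values at $P$ and
$Q$ therefore converge, which proves the first claim.

For (i), the derivative $\partial_i\Phi$ is homogeneous of degree zero, so we may assume
$v_i=w_i$ and $w\le v$. Submodularity, applied to $v$ and $w+te_i$, gives
$\Phi(v+te_i)-\Phi(v)\le\Phi(w+te_i)-\Phi(w)$ for $t>0$. For (ii), sublinearity gives
$\Phi(w+tv)-\Phi(w)\le t\Phi(v)$, with equality if $v=w$. In both cases, divide by $t$ and let
$t\downarrow0$.
\end{proof}

\section{Proofs for Section~\ref{sec:sort}}

\begin{proof}[Proof of Theorem~\ref{thm:sort}]
If $P^\epsilon\to Q_\epsilon$, then $\Phi(P^\epsilon)\ge\Phi(Q_\epsilon)$ for every
$\Phi\in\cS$. Letting $\epsilon\to0$ proves sufficiency. For necessity, suppose $P\dom Q$.

\medskip\noindent\emph{Step 1: the cone of operations.}
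Let $E$ be the real vector space with a basis element $\langle v\rangle$ for each $v$ in the unit
simplex. Extend the notation by $\langle\lambda v\rangle=\lambda\langle v\rangle$ for
$\lambda\ge0$, and let $\langle A\rangle$ be the sum over the columns of a nonnegative matrix $A$.
If $\langle A\rangle=\langle B\rangle$, then $A\to B$ by merging and splitting proportional
columns. Let $E_0$ be the kernel of the linear map $\langle v\rangle\mapsto v$. Let
$\cC\subseteq E_0$ be the convex cone of all finite sums of elements
\[
\langle v\rangle+\langle v'\rangle-\langle v+v'\rangle
\qquad\text{and}\qquad
\langle v\rangle+\langle v'\rangle-\langle v\vee v'\rangle-\langle v\wedge v'\rangle .
\]
Then $A\to B$ implies $\langle A\rangle-\langle B\rangle\in\cC$. In particular,
$e=\langle I\rangle-\langle\one\rangle\in\cC$, where $\one$ is a column of ones.

Every $x\in E_0$ equals $\langle A\rangle-\langle B\rangle$ for matrices with the same row sums.
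Appending a common column, we may take all row sums equal to some $\lambda>0$. Then
$\lambda I\to B$ and $A\to\lambda\one$ by garbling, so $\lambda e+x\in\cC$. Define
\[
\rho(x)=\inf\{\lambda\in\R:\lambda e+x\in\cC\}.
\]
The linear functional on $E$ induced by $v\mapsto\max_iv_i$ is nonnegative on $\cC$ and equals
$n-1>0$ at $e$. Hence $\rho$ is finite. It is also sublinear, and nonpositive on $\cC$.

\medskip\noindent\emph{Step 2: separation.}
Fix $\eta\in(0,1)$ and let $x=\langle P\rangle-\langle Q_\eta\rangle$. By the Hahn--Banach
theorem, there is a linear functional $\ell\le\rho$ on $E_0$ with $\ell(x)=\rho(x)$. Extend it
linearly to $E$ and put $\Phi(v)=-\ell(\langle v\rangle)$. Since $\ell\le0$ on $\cC$, the function
$\Phi$ is sublinear and submodular on $\R^n_+$, though possibly discontinuous at the boundary.

Its closure is $\bar\Phi(v)=\lim_{t\downarrow0}\Phi(v+t\one)$. This function is finite,
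continuous on $\R^n_+$, at most $\Phi$, and equal to $\Phi$ on positive vectors (Rockafellar,
1970, Theorems 7.4, 7.5, and 10.2). Sublinearity and submodularity pass to the limit, so
$\bar\Phi\in\cS$. The experiment $Q_\eta$ is a garbling of $Q$ with positive columns. Therefore
\[
-\rho(x)=\Phi(P)-\Phi(Q_\eta)\ge\bar\Phi(P)-\bar\Phi(Q_\eta)\ge0 .
\]
As $e\in\cC$, it follows that $\delta e+x\in\cC$ for every $\delta>0$.

\medskip\noindent\emph{Step 3: executing the operations.}
Put $A=[P,\delta I]$ and $B=[Q_\eta,\delta\one]$. By Step 2,
$\langle A\rangle-\langle B\rangle$ is a finite sum of generators of $\cC$. Collect their input
columns in a matrix $R$ and their output columns in $R'$. Then $R\to R'$ and
$\langle A\rangle+\langle R'\rangle=\langle B\rangle+\langle R\rangle$, so
\[
[A,R]\to[A,R']\to[B,R].
\]
The operations commute with scaling, so $[A/N,R/N]\to[B/N,R/N]$ for every integer $N\ge1$. Split
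$A$ into $N$ copies of $A/N$ and convert them one at a time. This gives $[A,R/N]\to[B,R/N]$.

Choose $N$ so large that the row sums of $R/N$ are at most $\delta$. Let $r$ be the column that
brings them up to $\delta$. Then $\delta I\to[R/N,r]$, and
\[
[P,2\delta I]\to[A,R/N,r]\to[B,R/N,r]\to[Q_\eta,2\delta\one]\to Q_\eta+(2\delta/m)J .
\]
Dividing by $1+2\delta$ yields $P^{\epsilon_1}\to Q_{\epsilon_2}$, where
$\epsilon_1=2\delta/(1+2\delta)$ and $\epsilon_2=(\eta+2\delta)/(1+2\delta)$. For small $\eta$
and $\delta$, both are at most $\epsilon$. Then $P^\epsilon\to P^{\epsilon_1}$ and
$Q_{\epsilon_2}\to Q_\epsilon$ by garbling, which completes the proof.
\end{proof}

\section{Proofs for Section~\ref{sec:mlrp}}

\begin{proof}[Proof of Theorem~\ref{thm:mlrp}]
Necessity follows from Lemma~\ref{lem:examples}(d). For sufficiency, fix a smooth $\Phi\in\cS$.
Let $P$ have $m$ signals; by splitting one, we may assume $m\ge2$.

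Let $\delta_k:[1,m]\to\R$ interpolate linearly the values $\delta_k(j)=\log(P_{k+1,j}/P_{kj})$.
By the MLRP, each $\delta_k$ is nondecreasing. For $t\in[1,m]^{n-1}$, define $v(t)$ by
\[
v_1(t)=1,\qquad v_{k+1}(t)=v_k(t)\,e^{\delta_k(t_k)} .
\]
Let $\gamma(s)=v(s,\dots,s)$, so that $\gamma(j)$ is proportional to the $j$-th column of $P$.
All functions of $s$ and $t$ below are continuous and piecewise smooth, and derivatives are taken
away from the integers.

\medskip\noindent\emph{Step 1: the two-state problems.}
Put $u_i(s)=\partial_i\Phi(\gamma(s))$ and $y_i=\gamma_i'/\gamma_i=\sum_{k<i}\delta_k'$, which is
nondecreasing in $i$. Write $\Phi_{ij}$ for the second derivatives at $\gamma(s)$. Homogeneity
gives $\sum_j\Phi_{ij}\gamma_j=0$, so $u_i'=\sum_j\Phi_{ij}\gamma_j(y_j-y_i)$. In the following
sum, the terms with $i,j>k$ cancel in pairs:
\[
H_k:=\sum_{i>k}\gamma_iu_i'
=\sum_{j\le k<i}(-\Phi_{ij})\,\gamma_i\gamma_j\,(y_i-y_j)\ge0 .
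\]
In particular, $H_0=H_n=0$. For $1\le k<n$, define $A_k$ and $B_k$ by
\[
A_k'=-H_k/\gamma_k,\qquad B_k'=H_k/\gamma_{k+1},
\]
with $A_k(1)=u_k(1)$, $B_k(1)=0$ for $k<n-1$, and $B_{n-1}(1)=u_n(1)$. Set $A_n=B_0=0$. Since
$\gamma_iu_i'=H_{i-1}-H_i$, we have $A_i+B_{i-1}=u_i$ for all $i$. Let
\[
\varphi_k(a,b)=\max_{s\in[1,m]}\{A_k(s)a+B_k(s)b\},
\]
a continuous sublinear function. The maximand has derivative $H_k(b/\gamma_{k+1}-a/\gamma_k)$.
Since $H_k\ge0$ and $\gamma_{k+1}/\gamma_k$ is nondecreasing, the maximum is attained at any $s$
with $e^{\delta_k(s)}=b/a$.

\medskip\noindent\emph{Step 2: the gap.}
Write $g_i(t)=A_i(t_i)+B_{i-1}(t_{i-1})$, omitting the terms $A_n$ and $B_0$. With $v=v(t)$,
Step 1 and Euler's identity give
\[
D(t):=\Phi(v)-\sum_{k<n}\varphi_k(v_k,v_{k+1})
=\sum_iv_i\bigl(\partial_i\Phi(v)-g_i(t)\bigr).
\]
Thus $D(s,\dots,s)=0$ for all $s$. Split the last sum as $D=D_k^-+D_k^+$, where $D_k^-$ collects
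the terms with $i\le k$. We have $\partial v_i/\partial t_k=\delta_k'(t_k)v_i$ for $i>k$, and this
derivative is zero for $i\le k$. Also $v_kA_k'(t_k)+v_{k+1}B_k'(t_k)=0$. Differentiating
$D=\Phi(v)-\sum_iv_ig_i$ therefore gives
\begin{equation}\label{eq:dD}
\frac{\partial D}{\partial t_k}=\delta_k'(t_k)\,D_k^+(t).
\end{equation}

Suppose that $t_k=s=\min_jt_j$, and let $\hat t=(t_1,\dots,t_k,s,\dots,s)$. We claim that
\begin{equation}\label{eq:claim}
D_k^+(t)\ge D(t)-D(\hat t).
\end{equation}
First, $v(t)\ge v(\hat t)$, with equality in the coordinates $i\le k$, and $g_i(t)=g_i(\hat t)$
for those $i$. Lemma~\ref{lem:smooth}(i) gives $D_k^-(t)\le D_k^-(\hat t)$. Second, with
$c=v_k(t)/\gamma_k(s)$, we have $v(\hat t)\le c\gamma(s)$, with equality in the coordinates
$i\ge k$. For $i>k$, the same lemma gives $\partial_i\Phi(v(\hat t))\ge u_i(s)=g_i(\hat t)$, so
$D_k^+(\hat t)\ge0$. Together, these facts give $D_k^-(t)\le D(\hat t)$, which is
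\eqref{eq:claim}.

\medskip\noindent\emph{Step 3: the gap is nonpositive.}
Let $D$ attain its maximum $M$ over $[1,m]^{n-1}$ at $t^*$. For $s\in[1,m]$, define
$t_k(s)=\max\{t_k^*,s\}$ and $f(s)=M-D(t(s))\ge0$. If $t_k^*<s$, then $t_k(s)=s$ is the smallest
coordinate of $t(s)$, so \eqref{eq:claim} gives $D_k^+(t(s))\ge-f(s)$. By \eqref{eq:dD}, for all
but finitely many $s$,
\[
f'(s)=-\sum_{k:\,t_k^*<s}\delta_k'(s)\,D_k^+(t(s))\le f(s)\sum_k\delta_k'(s).
\]
Since $f(1)=0$, Gr\"onwall's inequality yields $f(m)=0$. Hence $M=D(m,\dots,m)=0$. By
homogeneity, \eqref{eq:majorant} holds for every positive $v$ with
$\log(v_{k+1}/v_k)\in[\delta_k(1),\delta_k(m)]$ for all $k$, and it holds with equality at the
columns of $P$.

\medskip\noindent\emph{Step 4: comparison.}
The sublinear functions $(b-e^{\delta_k(m)}a)^+$ and $(e^{\delta_k(1)}a-b)^+$ have value zero at
$(P_k,P_{k+1})$. By hypothesis, they also have value zero at $(Q_k,Q_{k+1})$. Hence, almost
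everywhere, the likelihood vector of $Q$ either vanishes or lies in the range covered by Step 3.
Therefore
\[
\Phi(Q)\le\sum_k\varphi_k(Q_k,Q_{k+1})\le\sum_k\varphi_k(P_k,P_{k+1})=\Phi(P),
\]
and Lemma~\ref{lem:smooth} gives $P\dom Q$.
\end{proof}

\section{Proofs for Section~\ref{sec:location}}

\begin{proof}[Proof of Lemma~\ref{lem:odds}]
Fix a smooth $\Phi\in\cS$. Under the coupling for state $i$, we have $q_i(Y)>0$ almost surely,
and Lemma~\ref{lem:smooth}(i) gives $\partial_i\Phi(q(Y))\le\partial_i\Phi(w(S))$. Both sides are
at most $\Phi(e_i)$, so their expectations exist. For $\nu$-almost every $s$, the support of
$p(s)$ is contained in that of $w(s)$. Applying Lemma~\ref{lem:smooth}(ii) at both ends,
\[
\Phi(Q)=\sum_i\int\partial_i\Phi(q)\,dQ_i
\le\sum_i\int\partial_i\Phi(w)\,dP_i
=\int\sum_{i:p_i>0}p_i\,\partial_i\Phi(w)\,d\nu\le\Phi(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
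Let $W$ have density $e^{-U}$ and let $Z=T(W)$. It suffices to find a Borel function
$V:\R^d\to(-\infty,\infty]$ such that, for almost every $y$ under the law of $W$, the value
$V(T(y))$ is finite and
\begin{equation}\label{eq:potential}
V(T(y)+h)-V(T(y))\ge U(y+h)-U(y)\qquad\text{for all }h\in\R^d .
\end{equation}
Indeed, take $w_j(s)=e^{-V(s-x_j)}$, and in state $i$ couple $S=x_i+T(W)$ with $Y=x_i+W$. With
$h=x_i-x_j$, inequality \eqref{eq:potential} is the hypothesis of Lemma~\ref{lem:odds}.

\medskip\noindent(a) Here $U(y)=|y|^2/2$ up to a constant, and $T=\nabla\phi$. Let
$V(z)=\sup_y\{\langle z,y\rangle-\phi(y)\}$, which is lower semicontinuous. For
$z=\nabla\phi(y)$, convexity gives $V(z)=\langle z,y\rangle-\phi(y)$. The Lipschitz bound gives
$\phi(y+h)\le\phi(y)+\langle z,h\rangle+|h|^2/2$. Hence
\[
V(z+h)\ge\langle z+h,y+h\rangle-\phi(y+h)\ge V(z)+\langle y,h\rangle+|h|^2/2,
\]
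which is \eqref{eq:potential}. The second assertion follows from the contraction theorem of
Caffarelli (2000). It states that every strongly log-concave law is the law of $\nabla\phi(G)$
for a convex function $\phi$ with $1$-Lipschitz gradient.

\medskip\noindent(b) Take $U$ lower semicontinuous, $T(y)=\lambda y$, and
$V(z)=\lambda U(z/\lambda)$. Then \eqref{eq:potential} reads
$U(y+h)\le\lambda U(y+h/\lambda)+(1-\lambda)U(y)$, which holds by convexity.

\medskip\noindent(c) Let $K$ be the interior of $\{U<\infty\}$, let $\psi$ be the right
derivative of $U$ on $K$, and fix $y_0\in K$. Define $V(T(y))=\int_{y_0}^y\psi\,T'$ for $y\in K$,
and $V=\infty$ outside $T(K)$. This is consistent, because $T'=0$ between two points with the
same image. The function $V$ is Borel, because $T$ has a monotone right inverse.

Inequality \eqref{eq:potential} is trivial unless $T(y)+h=T(\tilde y)$ for some $\tilde y\in K$.
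If $h>0$, then $\tilde y\ge y+h$, and $T'$ takes values in $[0,1]$ and has integral $h$ over
$[y,\tilde y]$. Since $\psi$ is nondecreasing,
\[
V(T(y)+h)-V(T(y))=\int_y^{\tilde y}\psi\,T'\ge\int_y^{y+h}\psi=U(y+h)-U(y).
\]
The case $h<0$ follows by reflection.
\end{proof}

\section{Proofs for Section~\ref{sec:app}}

\begin{proof}[Proof of Corollary~\ref{cor:noise}]
A finite codebook uses finitely many points of $\R^d$, so part (a) follows from
Lemmas~\ref{lem:examples}(a) and~\ref{lem:codes}. For finitely supported $X$, part (b) follows
from Lemma~\ref{lem:examples}(b).

For general $X$ with law $\mu$, write $I_Z(\mu)=I(X;X+Z)$. Let $X_1,X_2,\dots$ be independent
with law $\mu$, and let $\mu_N$ be the empirical law of the first $N$. Let $K$ be uniform on
$\{1,\dots,N\}$ and independent of everything else. The output $X_K+Z$ depends on
$(X_1,\dots,X_N)$ only through $X_K$, which has law $\mu$. The chain rule and the finite case
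give
\[
I_Z(\mu)\ge I(X_K;X_K+Z\mid X_1,\dots,X_N)=\E\,I_Z(\mu_N)\ge\E\,I_W(\mu_N).
\]
Almost surely, $\mu_N\to\mu$ weakly, and mutual information is lower semicontinuous under weak
convergence of the joint law. Fatou's lemma yields $I_Z(\mu)\ge I_W(\mu)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dp}]
The truncated geometric mechanism $P$ has positive entries. The ratio $P_{k+1,j}/P_{kj}$ equals
$e^{-\epsilon}$ for $j\le k$ and $e^\epsilon$ for $j>k$, so $P$ satisfies the MLRP. For an
$\epsilon$-differentially private $Q$, the vector $(q_k,q_{k+1})$ lies almost everywhere in the
cone between the rays of slopes $e^{-\epsilon}$ and $e^\epsilon$. On this cone, a sublinear
function $\varphi$ is at most the linear function that agrees with it on the two rays. That linear
function has the same value at every experiment, so
$\varphi(Q_k,Q_{k+1})\le\varphi(P_k,P_{k+1})$. Theorem~\ref{thm:mlrp} applies.
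\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aishwarya, G., I. Alam, D. Li, S. Myroshnychenko, and O. Zatarain-Vera (2023). Entropic exercises
around the Kneser--Poulsen conjecture. \emph{Mathematika} 69. arXiv:2210.12842.

Aishwarya, G., and D. Li (2025). The Kneser--Poulsen phenomena for entropy. \emph{International
Mathematics Research Notices}.

Bakry, D., and M. Ledoux (1996). L\'evy--Gromov's isoperimetric inequality for an infinite
dimensional diffusion generator. \emph{Inventiones Mathematicae} 123, 259--281.

Blackwell, D. (1953). Equivalent comparisons of experiments. \emph{Annals of Mathematical
Statistics} 24, 265--272.

Boll, C. (1955). \emph{Comparison of Experiments in the Infinite Case}. Ph.D. thesis, Stanford
University.

Caffarelli, L. A. (2000). Monotonicity properties of optimal transportation and the FKG and
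related inequalities. \emph{Communications in Mathematical Physics} 214, 547--563.

Chen, K. (2025). Ranking statistical experiments via the linear convex order and the Lorenz
zonoid: Economic applications. arXiv:2502.06530.

Cheng, X., and Y. Kim (2026). On the monotonicity of information measures. arXiv:2404.15158.

Di Tillio, A., M. Ottaviani, and P. N. S{\o}rensen (2021). Strategic sample selection.
\emph{Econometrica} 89, 911--953.

Diggavi, S. N., and T. M. Cover (2001). The worst additive noise under a covariance constraint.
\emph{IEEE Transactions on Information Theory} 47, 3072--3081.

El Gamal, A. (1979). The capacity of a class of broadcast channels. \emph{IEEE Transactions on
Information Theory} 25, 166--169.

Ghosh, A., T. Roughgarden, and M. Sundararajan (2012). Universally utility-maximizing privacy
mechanisms. \emph{SIAM Journal on Computing} 41, 1673--1693.

Hunter, D. (1976). An upper bound for the probability of a union. \emph{Journal of Applied
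Probability} 13, 597--603.

Ihara, S. (1978). On the capacity of channels with additive non-Gaussian noise. \emph{Information
and Control} 37, 34--39.

Jewitt, I. (2007). Information order in decision and agency problems. Working paper, Nuffield
College.

Kim, Y. (2023). Comparing information in general monotone decision problems. \emph{Journal of
Economic Theory} 211.

Lehmann, E. L. (1988). Comparing location experiments. \emph{Annals of Statistics} 16, 521--533.

Lorentz, G. G. (1953). An inequality for rearrangements. \emph{American Mathematical Monthly} 60,
176--179.

Meyer, M., and B. Strulovici (2015). Beyond correlation: Measuring interdependence through
complementarities. Working paper.

M\"uller, A. (2013). Duality theory and transfers for stochastic order relations. In
\emph{Stochastic Orders in Reliability and Risk}. Springer.

Quah, J. K.-H., and B. Strulovici (2009). Comparative statics, informativeness, and the interval
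dominance order. \emph{Econometrica} 77, 1949--1992.

Rehder, W. (1980). On the volume of unions of translates of a convex set. \emph{American
Mathematical Monthly} 87, 382--384.

Rockafellar, R. T. (1970). \emph{Convex Analysis}. Princeton University Press.

Schmutte, I. M., and N. Yoder (2022). Information design for differential privacy.
arXiv:2202.05452.

Shamai, S., and S. Verd\'u (1992). Worst-case power-constrained noise for binary-input channels.
\emph{IEEE Transactions on Information Theory} 38, 1494--1511.

Torgersen, E. (1991). \emph{Comparison of Statistical Experiments}. Cambridge University Press.

Whitmeyer, M., and Z. Zhao (2026). The dividing-the-pie order. arXiv:2612.33092.

\endgroup
\end{document}
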